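\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbf{S}^1}
\newcommand{\RP}{\R\mathbf{P}^1}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cl}[1]{\overline{G}^{\,#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\title{Non-discrete groups acting analytically on the circle\\
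have non-amenable orbit relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Carri\`ere and Ghys proved that the orbits of a countable dense subgroup of
$\PSL(2,\R)$ on the circle form a non-amenable equivalence relation. We prove
the same for every finitely generated, non-abelian, minimal group of
real-analytic circle diffeomorphisms which is not locally discrete. In class
$C^3$, we show under the same hypotheses that the action is non-amenable in the
sense of Zimmer. Outside the projective case, the proof makes no use of free
subgroups.
\end{abstract}

\tableofcontents

\section{Foreword and results}

For countable subgroups of $\PSL(2,\R)$, discreteness can be read from the
partition of the circle into orbits, up to sets of zero Lebesgue measure. The
orbit relation of a Fuchsian group is amenable: almost everywhere, it is an
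increasing union of measurable relations with finite classes. That of a dense
subgroup is never amenable, by a theorem of Carri\`ere and Ghys \cite{CG}.

Subgroups of $\Diff^\omega_+(\T)$ fall into two similar classes. The
\emph{locally discrete} ones (Definition~\ref{d:discrete}) resemble Fuchsian
groups, and have been classified in many cases \cite{A,Der,DKN18}. The others
resemble dense subgroups of a Lie group, and one expects the theorem of
Carri\`ere and Ghys to hold for them. We know this problem as a question of
Ghys; see \cite{Nav18} for a survey of the surrounding problems. Our first
result answers it.

\begin{thmA}\label{t:A}
Let $G\subset\Diff^\omega_+(\T)$ be a finitely generated, non-abelian group
acting minimally. If $G$ is not locally discrete, in particular if it is not
discrete in the $C^1$ topology, then its orbit equivalence relation is not
amenable with respect to the Lebesgue measure.
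\end{thmA}

Analyticity is only needed to know that almost every stabilizer is trivial.
What we actually prove is the following.

\begin{thmA}\label{t:B}
Let $G\subset\Diff^3_+(\T)$ be a finitely generated, non-abelian group acting
minimally. If $G$ is not locally discrete, then its action on
$(\T,\mathrm{Leb})$ is not amenable. If moreover almost every stabilizer is
amenable, then the orbit equivalence relation is not amenable.
\end{thmA}

\paragraph{Motivations --}
Amenability of the relation is a much weaker property than amenability of the
group, as free Fuchsian groups show. By \cite{CFW}, it means that the orbits
are almost everywhere those of a single non-singular transformation. Theorem
\ref{t:A} says that this forces strong rigidity. Here are two illustrations,
proved in \S\ref{ss:end}. An action is \emph{expanding} if every point $x$
satisfies $g'(x)>1$ for some $g$ in the group.

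\begin{cor}\label{c:rot}
Let $f,g\in\Diff^\omega_+(\T)$ be non-commuting elements, where $f$ has
irrational rotation number. Then the orbit relation of $\langle f,g\rangle$ is
not amenable.
\end{cor}

\begin{cor}\label{c:rigid}
Let $G\subset\Diff^\omega_+(\T)$ be finitely generated, non-abelian and minimal.
\begin{enumerate}
\item If the action is expanding, its orbit relation is amenable if and only if
$G$ is analytically conjugate to a finite central extension of a cocompact
Fuchsian group.
\item If $G$ has infinitely many ends and its orbit relation is amenable, then
$G$ is virtually free.
\end{enumerate}
\end{cor}

\paragraph{State of the art --}
The theorem of Carri\`ere and Ghys was extended to all connected Lie groups by
Zimmer \cite{Z87}. Breuillard and Gelander \cite{BG} gave another proof, and
Boutonnet, Ioana and Salehi Golsefidy \cite{BIS} obtained a local spectral gap
for dense subgroups with algebraic entries. All these works depend on
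linearity. The argument of \cite{CG} starts from two elements close to the
identity which generate a free group, and it applies to diffeomorphisms
whenever such elements can be found. However, as far as we know, the Tits
alternative is still open in $\Diff^\omega_+(\T)$.

Three points are not settled here. We do not treat class $C^2$. For
non-analytic groups with non-amenable stabilizers, we obtain non-amenability of
the action but not of the relation. Finally, we do not address the converse of
Theorem~\ref{t:A} beyond Corollary~\ref{c:rigid}.

\paragraph{Origin of the arguments --}
Our starting point is the proof of a Duminy type theorem by Alvarez, Filimonov,
Kleptsyn, Malicet, Meni\~no, Navas and Triestino \cite{A}. They face intervals
whose lengths are not summable, so that affine distortion is out of control.
They observe that the \emph{squares} of the lengths are summable, and that this
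is all that projective distortion requires. The Schwarzian derivative then
gives an alternative, one side of which is an invariant projective structure.
We use both parts of this idea. A sum of squares lets us carry elements close
to the identity from an arbitrarily small interval to a hyperbolic fixed point
(\S\ref{ss:step1}). The Schwarzian alternative then becomes the following
statement, whose terms are defined in \S\ref{ss:dyn}.

\begin{thmA}\label{t:C}
Under the hypotheses of Theorem~\ref{t:B}, at least one of the following holds:
\begin{itemize}
\item $G$ is $C^3$ conjugate to a subgroup of a finite cover of $\PSL(2,\R)$;
\item in some linear chart, the local $C^2$ closure of $G$ contains every
compactly supported $C^\infty$ diffeomorphism of $\R$.
\end{itemize}
\end{thmA}

For analytic maps, results of this kind go back to Nakai, Rebelo, Loray and
Belliart \cite{Nak,Reb,LR,Bel}, and Lemma~\ref{l:zoom} and \S\ref{ss:step3}
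follow their method. The difficulty in the non-analytic case is pointed out in
\cite{DKN18}.

In the second case of Theorem~\ref{t:C} we use another borrowed idea: to
iterate, along nested intervals, a Lipschitz map of the Hilbert ball without
approximate fixed points, and to conclude by a variance computation. We recall
it from the recent proof that Thompson's group $F$ is not amenable \cite{OAI};
no statement of that work is used. There the maps are exactly affine on dyadic
intervals. Here no element need be affine anywhere, and amenability only
provides measures depending measurably on a base point.
Proposition~\ref{p:energy} and \S\ref{ss:corr} deal with these two issues.

\paragraph{Outline of the paper --}
Section~\ref{s:basic} lists the results that we quote. Section~\ref{s:tech}
contains two distortion estimates, one projective and one affine.
Theorem~\ref{t:C} is proved in Section~\ref{s:C}, and the other statements in
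Section~\ref{s:B}.

\section{Basic definitions and preliminaries}\label{s:basic}

\subsection{Amenable actions}

Let $G$ be a countable group of $C^1$ diffeomorphisms of $\T=\R/\Z$. It acts by
left translation on the set $\mathrm{Prob}(G)\subset\ell^1(G)$ of probability
measures on $G$.

\begin{dfn}\label{d:amen}
The action on $(\T,\mathrm{Leb})$ is \emph{amenable} if there are measurable
maps $\pi_n:\T\to\mathrm{Prob}(G)$ such that
\[
\int_{\T}\|g\,\pi_n(x)-\pi_n(gx)\|_1\,dx\longrightarrow0
\qquad\text{for every }g\in G.
\]
\end{dfn}

This is equivalent to Zimmer's definition \cite{Z78,AR}. After a truncation, we
may assume that for each $n$ all the measures $\pi_n(x)$ are supported on one
finite set $F_n\subset G$.

\begin{thm}[\cite{AEG,AR}]\label{t:AEG}
The action is amenable if and only if its orbit equivalence relation is
amenable and almost every stabilizer is an amenable group.
\end{thm}

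\begin{thm}[Carri\`ere, Ghys \cite{CG}]\label{t:CG}
The action of a countable dense subgroup of $\PSL(2,\R)$ on $\RP$ is not
amenable with respect to the Lebesgue measure.
\end{thm}

\subsection{Dynamics}\label{ss:dyn}

\begin{dfn}\label{d:discrete}
A minimal group $G\subset\Diff^1_+(\T)$ is \emph{not locally discrete} if there
are an open interval $I_0$, a compact interval $J_0\subset I_0$ and elements
$g_k\in G$ which tend to the identity in $C^1(I_0)$, none of which is the
identity on $J_0$.
\end{dfn}

For analytic groups the last condition just says that $g_k\ne\id$, and we
recover the notion used in \cite{A}.

We write $\mN(g)=g''/g'$ for the nonlinearity and
$\mS(g)=\mN(g)'-\frac12\mN(g)^2$ for the Schwarzian derivative. They satisfy
\begin{equation}\label{e:cocycle}
\mN(fg)=g'\,\mN(f)\circ g+\mN(g),\qquad
\mS(fg)=(g')^2\,\mS(f)\circ g+\mS(g).
\end{equation}

\paragraph{Linear charts --}
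Let $G\subset\Diff^3_+(\T)$ be finitely generated, non-abelian and minimal. It
preserves no probability measure, since otherwise it would be conjugate to a
group of rotations. By the version of Sacksteder's theorem in \cite{DKN07},
some $f\in G$ has a fixed point $p$ with $\mu=f'(p)<1$. Taking a power, we
assume $\mu\le1/10$. By Sternberg's theorem \cite[\S3.6]{Nav11}, there is a
$C^3$ diffeomorphism from the basin of $p$ onto $\R$ which conjugates $f$ to
$x\mapsto\mu x$. We call it a \emph{linear chart} at $p$. Conjugating $f$, we
get a linear chart at every point of the orbit of $p$.

In a linear chart, elements of $G$ are partially defined maps of $\R$. For
$r=1,2$, the \emph{local $C^r$ closure} $\cl r$ is the set of $C^r$ maps
$\phi:V\to\R$, with $V$ an open interval and $\phi'>0$, which on every compact
subinterval of $V$ are $C^r$ limits of elements of $G$. This set is stable
under restriction, composition and inversion. It also contains every map with
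positive derivative which is a $C^r$ limit of its members on compact
subintervals.

\begin{thm}[Kuiper, Goldman; see {\cite[Section 5]{A}}]\label{t:KG}
A non-abelian subgroup of $\Diff^3_+(\T)$ which preserves a $C^3$ projective
structure is $C^3$ conjugate to a subgroup of a finite cover of $\PSL(2,\R)$.
\end{thm}

\section{More technical preliminaries}\label{s:tech}

\subsection{Projective distortion on an arc}\label{ss:proj}

An \emph{arc} is an open interval $I=(a,b)\subset\T$ of length less than $1$.
For $x\in I$ we put
\[
m(I,x)=(x-a)(b-x).
\]
Let $\varphi=\varphi_{I,x}:\R\to I$ be the hyperbolic parametrization of $I$
centred at $x$. It is defined by $\varphi(0)=x$ and
$\varphi^{-1}(z)=\log\frac{z-a}{b-z}+\mathrm{const}$. We have
$\varphi'=m(I,\varphi)/|I|$ and $\mN(\varphi)=(a+b-2\varphi)/|I|$, so that
\begin{equation}\label{e:phi}
|\mN(\varphi)|\le1,\qquad m(I,\varphi(y))\le e^{|y|}\,m(I,x).
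\end{equation}
For a diffeomorphism $g$, set
$\ell_g(v,w)=\log\int_0^1g'(v+t(w-v))\,dt$. This is the logarithm of the
difference quotient of $g$. The map
$\sigma=\varphi_{gI,gx}^{-1}\circ g\circ\varphi_{I,x}$ fixes $0$, and at
$y=\varphi_{I,x}^{-1}(z)$ it satisfies
\begin{equation}\label{e:hyp}
\log\sigma'(y)=\ell_g(z,z)+\ell_g(a,b)-\ell_g(a,z)-\ell_g(z,b).
\end{equation}

\begin{lem}\label{l:proj}
For every finite set $\cG\subset\Diff^3_+(\T)$ there is $C_0>0$ such that, for
all $g\in\cG$, all arcs $I$ and all $x\in I$, the functions $|\log\sigma'|$ and
$|\mN(\sigma)|$ are at most $C_0\,m(I,x)$ on $[-2,2]$.
\end{lem}

\begin{proof}
The function $\ell_g$ is of class $C^2$, so $c=\partial_1\partial_2\ell_g$ is
continuous and bounded on $\{|v-w|\le1\}$. (On the diagonal it equals
$\mS(g)/6$.) By \eqref{e:hyp},
\[
\log\sigma'(y)=-\int_a^z\!\!\int_z^b c(v,w)\,dw\,dv.
\]
This is at most $\|c\|_\infty\,m(I,z)$ in absolute value. Its derivative in $z$
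is at most $\|c\|_\infty|I|$, and $dz/dy=m(I,z)/|I|$. We conclude by
\eqref{e:phi}.
\end{proof}

\subsection{The energy of a finite set}\label{ss:energy}

Let $\mathbb B$ be the closed unit ball of the real Hilbert space $\ell^2$.

\begin{thm}[Benyamini, Sternfeld \cite{BS}]
There are $L,\gamma>0$ and an $L$-Lipschitz map $\Phi:\mathbb B\to\mathbb B$
such that $\|\Phi(v)-v\|\ge\gamma$ for every $v\in\mathbb B$.
\end{thm}

Fix smooth probability densities $\psi$ and $\chi$ on $\R$, supported in
$[1/4,1/2]$ and $[1/2,1]$ respectively. Then fix $\theta\in(0,1/4]$ with
\begin{equation}\label{e:theta}
L\theta\le\tfrac12,\qquad 16L^2\|\psi\|_\infty\,\theta<\gamma^2.
\end{equation}
We identify a bounded open interval with the pair of its endpoints. Let
$\kappa$ be the probability measure on subintervals $(a,b)$ of $(0,1)$ with
density
\[
k(a,b)=\theta^{-1}\,\psi(a)\,\chi\big((b-a)/\theta\big).
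\]
For a bounded open interval $I\subset\R$, let $\kappa_I$ be the image of
$\kappa$ under the increasing affine map from $(0,1)$ onto $I$. It is carried
by subintervals of $I$ of length between $\theta|I|/2$ and $\theta|I|$.

\begin{lem}\label{l:kernel}
There is $C_1>0$ such that every increasing $C^2$ diffeomorphism $g$ defined on
$\overline I$ satisfies, in total variation,
\[
\|g^*\kappa_{gI}-\kappa_I\|\le C_1\,|I|\sup_I|\mN(g)|.
\]
\end{lem}

\begin{proof}
Both sides are unchanged by affine changes of coordinates in the source and in
the target, so let $I=gI=(0,1)$. Put $\eps=\sup_I|\mN(g)|$. The left side is at
most $2$, so we may assume $\eps\le1$. As $g'$ takes the value $1$, we get
$|g'-1|\le2\eps$ and $|g-\id|\le2\eps$. The density of $g^*\kappa$ is
$k(ga,gb)\,g'(a)g'(b)$. Since $k$ is Lipschitz, it differs from $k(a,b)$ by
$O(\eps)$, uniformly on the unit square.
\end{proof}

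\begin{dfn}
The \emph{energy} of a finite set $\Lambda\subset\R$ on a bounded open interval
$I$ is the vector of $\mathbb B$ given by
\[
\cE(\Lambda,I)=
\begin{cases}
0&\text{if }\#(\Lambda\cap I)\le1,\\[2pt]
\Phi\left(\displaystyle\int\cE(\Lambda,J)\,d\kappa_I(J)\right)&\text{otherwise.}
\end{cases}
\]
\end{dfn}

Let $d$ be the least distance between two points of $\Lambda$. The first case
applies when $|I|\le d$. Hence the formula defines $\cE(\Lambda,I)$ for
$|I|\le\theta^{-n}d$ by induction on $n$. The result is a Borel function of
$I$, and it depends on $\Lambda$ only through $\Lambda\cap I$.

Each level of the recursion multiplies errors by $L$, but affine distortion
decays faster than that. This gives an estimate which is uniform in $\Lambda$.

\begin{prop}\label{p:energy}
Let $K=2LC_1$. For every finite set $\Lambda$ and every increasing $C^2$
diffeomorphism $g$ defined on $\overline I$,
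\[
\big\|\cE\big(g(\Lambda\cap I),gI\big)-\cE(\Lambda,I)\big\|
\le K\,|I|\sup_I|\mN(g)|.
\]
\end{prop}

\begin{proof}
We use the same induction. If $\#(\Lambda\cap I)\le1$, both energies vanish.
Otherwise, put $\Lambda'=g(\Lambda\cap I)$ and $\eps=|I|\sup_I|\mN(g)|$. We have
\[
\int\cE(\Lambda',J')\,d\kappa_{gI}(J')
=\int\cE(\Lambda',gJ)\,d(g^*\kappa_{gI})(J).
\]
By Lemma~\ref{l:kernel}, replacing $g^*\kappa_{gI}$ by $\kappa_I$ changes this
vector by at most $C_1\eps$. By induction, replacing then $\cE(\Lambda',gJ)$ by
$\cE(\Lambda,J)$ changes it by at most $K\theta\eps$. So the two energies
differ by at most $L(C_1+K\theta)\eps$, which is at most $K\eps$ by
\eqref{e:theta}.
\end{proof}

\section{Theorem~\ref{t:C}: Projective structure or local density}\label{s:C}

\subsection{Outline}

In this section $G$ satisfies the hypotheses of Theorem~\ref{t:B}. In Step 1 we
find translations in the local $C^1$ closure of $G$. In Step 2 we show that
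they lie in the local $C^2$ closure, as Proposition~\ref{p:energy} requires. In
Step 3 we enlarge this closure by means of an element with non-zero Schwarzian
derivative. The first two steps both rely on the following rescaling.

\begin{lem}\label{l:zoom}
In a linear chart, let $u_k\in G$ be defined on $[-\rho_k,\rho_k]$, with
\[
u_k(0)\ne0,\qquad u_k(0)/\rho_k\to0,\qquad
\sup_{[-\rho_k,\rho_k]}|u_k'-1|\to0.
\]
Then $\cl1$ contains all translations of $\R$. If moreover
$\rho_k\sup_{[-\rho_k,\rho_k]}|u_k''|$ is bounded, then so does $\cl2$.
\end{lem}

\begin{proof}
Fix $\eps>0$ and choose $n_k\in\Z$ with $\mu\eps<\mu^{-n_k}|u_k(0)|\le\eps$.
The element $v_k=f^{-n_k}u_kf^{n_k}$ is defined on $[-R_k,R_k]$, where
$R_k=\mu^{-n_k}\rho_k\to\infty$. On this interval $v_k'\to1$ and
$|v_k''|\le\rho_k\sup|u_k''|/R_k$. Thus a subsequence converges on compact sets
to a translation by some $s$ with $\mu\eps\le|s|\le\eps$. The convergence is
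$C^1$, and it is $C^2$ under the extra hypothesis. The translations in the
closure form a closed subgroup of $\R$, and we have shown that it is not
discrete.
\end{proof}

\subsection{Step 1: Reaching a hyperbolic fixed point}\label{ss:step1}

\begin{prop}\label{p:step1}
There is a linear chart in which $\cl1$ contains all translations.
\end{prop}

The elements $g_k$ of Definition~\ref{d:discrete} may have very small supports,
which avoid any given hyperbolic fixed point. We shall move them by conjugation
and pay for the distortion with a sum of squares.

\begin{proof}
Let $\cG$ be a finite symmetric generating set, $C_0$ the constant of
Lemma~\ref{l:proj}, and $D=\max_{s\in\cG}\|s'\|_\infty^2\ge1$. Then
$m(I,x)\le D\,m(sI,sx)$ for $s\in\cG$. Put $C_2=C_0D$. Take $I_0$, $J_0$ and
$g_k$ as in Definition~\ref{d:discrete}. Fix $\delta>0$ such that the
$3\delta$-neighbourhood of $J_0$ lies in $I_0$ and
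\begin{equation}\label{e:delta}
2C_2\delta\le1,\qquad 2D\delta<1.
\end{equation}
By minimality, there is a finite set $P$ of points admitting linear charts
such that the components of $\T\setminus P$ have length at most $\delta$.

It suffices to find, for arbitrarily small $\eta>0$, a point $q\in P$, an
element $u\in G$ and $\rho\in(0,1]$ such that
\begin{equation}\label{e:goal}
0<|u(q)-q|\le20\eta\rho,\qquad
|\log u'|\le20\eta\quad\text{on }[q-\rho,q+\rho].
\end{equation}
Indeed, the same $q$ then occurs for a sequence $\eta\to0$. After replacing
$\rho$ by its minimum with a small constant, we can apply Lemma~\ref{l:zoom} in
a linear chart at $q$.

If infinitely many $g_k$ move a point of $P$ at distance at most $\delta$ from
$J_0$, we get \eqref{e:goal} with $\rho=\delta$. So assume that, for large $k$,
the element $g_k$ fixes all these points. As it moves a point of $J_0$, there
is an arc $U_k\subset I_0$ such that $g_k$ fixes the endpoints of $U_k$ and no
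point inside. From now on, fix $\eta\in(0,1/10]$.

\smallskip
\emph{Good sets.}
Let $t\in[0,1]$. A pair $(I,x)$, with $I$ an arc and $x\in I$, is
\emph{$t$-good} if there is $u\in G$ such that
$\tilde u=\varphi_{I,x}^{-1}\,u\,\varphi_{I,x}$ is defined on
$[-e^{-t},e^{-t}]$ and satisfies there
\[
\tilde u(0)\ne0,\qquad |\tilde u-\id|\le\eta e^t,\qquad
|\log\tilde u'|\le\eta e^t.
\]
An open set $\Omega\subset\T$ is \emph{$t$-good} if every $x\in\Omega$ lies in
an arc $I\subset\Omega$ such that $(I,x)$ is $t$-good. Let $\Omega_t$ be the
union of all $t$-good open sets. It is $t$-good, and it increases with $t$. We
record three facts.

(a) \emph{The set $\Omega_0$ is not empty.} Take $k$ so large that
$|\log g_k'|\le\eta/4$ on $U_k=(a,b)$. In the hyperbolic coordinate, $g_k$
moves the point $z$ by $\ell_{g_k}(a,z)-\ell_{g_k}(z,b)$, and the logarithm of
its derivative is given by \eqref{e:hyp}. Both are at most $\eta$ in absolute
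value. Hence $U_k$ is $0$-good.

(b) \emph{Let $(I,x)$ be $t$-good, $s\in\cG$ and $\tau=C_0\,m(I,x)$. If
$t+\tau\le1$, then $(sI,sx)$ is $(t+\tau)$-good.} Indeed, the element
$sus^{-1}$ is represented by $\sigma\tilde u\sigma^{-1}$, with $\sigma$ as in
Lemma~\ref{l:proj}. Since $\tilde u$ takes values in $[-2,2]$, this map is
defined on $[-e^{-t-\tau},e^{-t-\tau}]$ and moves points by at most
$\eta e^{t+\tau}$. Moreover
\[
\big|\log(\sigma\tilde u\sigma^{-1})'\circ\sigma\big|
\le|\log\tilde u'|+|\log\sigma'\circ\tilde u-\log\sigma'|
\le(1+\tau)\,\eta e^t\le\eta e^{t+\tau}.
\]

(c) \emph{If some $q\in P$ belongs to $\Omega_1$, then \eqref{e:goal} holds.}
Let $(I,q)$ be $1$-good, $\varphi=\varphi_{I,q}$ and $\rho=\varphi'(0)/4$. By
\eqref{e:phi}, the interval $\varphi([-1/e,1/e])$ contains $[q-\rho,q+\rho]$.
On it we have $|\log u'|\le2e\eta$, and
$|u(q)-q|\le e\eta\,e^{e\eta}\varphi'(0)\le20\eta\rho$.

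\smallskip
\emph{The sum of squares.}
By (c), it remains to rule out that $\Omega_1\cap P=\emptyset$. Suppose this is
the case. Then, for every $t\in[0,1]$, the components $U$ of $\Omega_t$ are
arcs of length at most $\delta$. Set
\[
W_t=\bigcup_U U\times U,\qquad
\Psi(t)=\mathrm{area}(W_t)=\sum_U|U|^2\le\delta.
\]
The function $\Psi$ is non-decreasing. Let $t$ be the supremum of those
$t'\in[0,1]$ for which $\Psi(t')\ge4\delta t'$. Then $t\le1/4$, and
$\Psi(t)\ge4\delta t$ by monotonicity. Therefore
\begin{equation}\label{e:slope}
\Psi(t+\tau)-\Psi(t)<4\delta\tau\qquad\text{for }0<\tau\le3/4.
\end{equation}

We claim that $\Omega_t$ is invariant. Otherwise there are a component $U$ of
$\Omega_t$ and $s\in\cG$ with $sU\not\subset\Omega_t$. Write $sU=(a',b')$ and
\[
m_*=\sup\{m(sU,y)\mid y\in sU\setminus\Omega_t\}>0.
\]
We have $m_*\le D\delta^2$, so $C_2m_*\le3/4$ by \eqref{e:delta}.

Let $y\in sU\setminus\Omega_t$ and $x=s^{-1}y$. There is an arc $I\subset U$
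such that $(I,x)$ is $t$-good, and $m(I,x)\le m(U,x)\le Dm_*$. By (b), the pair
$(sI,y)$ is $(t+C_2m_*)$-good. Thus the open set $\Omega_t\cup sU$ is
$(t+C_2m_*)$-good, and
\[
W_{t+C_2m_*}\supset W_t\cup(sU\times sU).
\]
For $y$ as above, the rectangles $(a',y)\times(y,b')$ and $(y,b')\times(a',y)$
are disjoint from $W_t$. Indeed, a component of $\Omega_t$ does not contain
$y$, and it is too short to contain $\T\setminus sU$. Each rectangle has area
$m(sU,y)$. Taking the supremum over $y$ and using \eqref{e:slope}, we get
\[
2m_*\le\Psi(t+C_2m_*)-\Psi(t)<4\delta C_2m_*,
\]
which contradicts \eqref{e:delta}.

So $\Omega_t$ is an invariant open set. It is not empty by (a), and it misses
$P$. This is impossible for a minimal action.
\end{proof}

\subsection{Step 2: From $C^1$ to $C^2$}\label{ss:step2}

For the rest of this section we work in the chart of Proposition~\ref{p:step1}.

\begin{lem}\label{l:charts}
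There is $C>1$ with the following property. For all $x\in[-2,2]$ and
$\rho\in(0,1]$ there is $w\in G$ which maps $[-3,3]$ into itself, such that
$x\in w([-1,1])$ and, on $[-3,3]$,
\[
C^{-1}\rho\le w'\le C\rho,\qquad |w''|\le C\rho,\qquad|w'''|\le C\rho.
\]
\end{lem}

\begin{proof}
The maps $y\mapsto\mu y+s$ belong to $\cl1$. Approximating finitely many of
them, with $|s|\le2$, we find a finite set $E\subset G$ with two properties.
Each $h\in E$ maps $[-3,3]$ into itself with derivative in $[\mu/2,1/2]$, and
the intervals $h([-1,1])$, $h\in E$, cover $[-2,2]$. Choose successively
$h_1,h_2,\ldots\in E$ so that $x\in h_1\cdots h_n([-1,1])$ for every $n$. By
\eqref{e:cocycle}, the nonlinearity and the Schwarzian derivative of
$w=h_1\cdots h_n$ are bounded by constant multiples of $\sum2^{-j}$ and
$\sum4^{-j}$. Hence $\sup w'/\inf w'$, $w''/w'$ and $w'''/w'$ are uniformly
bounded. Stop at the first $n\ge1$ for which $\sup w'\le\rho$.
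\end{proof}

\begin{prop}\label{p:step2}
The closure $\cl2$ contains all translations.
\end{prop}

\begin{proof}
Suppose it does not.

\begin{claim}
Let $V\subset[-2,2]$ be an open interval. Let $u_k\in G$ tend to the identity
in $C^1(V)$, with uniformly bounded second derivatives on $V$. Then, on each
compact subinterval of $V$, we have $u_k=\id$ for all large $k$.
\end{claim}

\begin{proof}[Proof of the claim]
Otherwise, along a subsequence, there are points $x_k$ in a compact subset of
$V$ with $d_k=|u_k(x_k)-x_k|>0$. Put $\eps_k=d_k+\sup_V|u_k'-1|$ and
$\rho_k=d_k/\sqrt{\eps_k}$; both tend to $0$. Let $w_k$ be given by
Lemma~\ref{l:charts} for $(x_k,\rho_k)$. On $w_k([-3,3])$, the function
$|u_k-\id|$ differs from $d_k$ by $O(\rho_k\eps_k)=o(d_k)$. So it does not
vanish there, and it is $o(\rho_k)$. It follows that $v_k=w_k^{-1}u_kw_k$ is
defined on $[-2,2]$, has no fixed point there, and tends uniformly to the
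identity. As the $\mN(w_k)$ are uniformly bounded, the chain rule shows that
$v_k'\to1$, and \eqref{e:cocycle} shows that the $v_k''$ are uniformly bounded.
By Lemma~\ref{l:zoom}, $\cl2$ contains all translations, against our
assumption.
\end{proof}

By Proposition~\ref{p:step1}, there are $u_k\in G$ tending to the identity in
$C^1([-1,1])$ with $u_k(0)\ne0$. By the claim,
\[
M_k=\max_{|x|\le1}\,(1-|x|)\,|u_k''(x)|\longrightarrow\infty.
\]
We rescale at a point $x_k$ where the maximum is attained, as in the lemmas of
Zalcman and Brody. Put $\rho_k=1/|u_k''(x_k)|=(1-|x_k|)/M_k$. On the interval
of centre $x_k$ and radius $M_k\rho_k/2$ we have $|u_k''|\le2/\rho_k$.

Let $w_k$ and $\widetilde w_k$ be given by Lemma~\ref{l:charts} for
$(x_k,\rho_k)$ and $(u_k(x_k),\rho_k)$. Passing to a subsequence, the points
$w_k^{-1}(x_k)$ converge to some $y\in[-1,1]$. The elements
$\sigma_k=\widetilde w_k^{-1}u_kw_k$ are defined on a fixed neighbourhood of
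$y$, where $\sigma_k$, $\sigma_k'$, $1/\sigma_k'$ and $\sigma_k''$ are
uniformly bounded. Passing to a further subsequence, they converge there in the
$C^1$ topology. The claim applies to $\sigma_{k+1}^{-1}\sigma_k$ near $y$.
Hence, on a fixed compact neighbourhood $Y$ of $y$, all the $\sigma_k$ with $k$
large coincide with one $C^3$ map $\sigma$.

Thus $u_k=\widetilde w_k\,\sigma\,w_k^{-1}$ on $w_k(Y)$. By
Lemma~\ref{l:charts}, there are constants $c,C'>0$ such that
$|u_k'''|\le C'\rho_k^{-2}$ on $[x_k,x_k+c\rho_k]$ for large $k$. Decreasing
$c$, we may assume $cC'\le1$. Taylor's formula gives
\[
|u_k'(x_k+c\rho_k)-u_k'(x_k)|\ge c-C'c^2/2\ge c/2.
\]
This contradicts the fact that $u_k'\to1$ uniformly on $[-1,1]$.
\end{proof}

\subsection{Step 3: The Schwarzian alternative}\label{ss:step3}

Call a $C^\infty$ vector field $X$ on $\R$ \emph{admissible} if, for every
compact interval $Q$, there are positive numbers $\eps_k\to0$ and maps
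$\phi_k\in\cl2$ such that $(\phi_k-\id)/\eps_k\to X$ in $C^2(Q)$. We write
vector fields as functions.

\begin{lem}\label{l:flow}
A field is admissible if and only if all the maps of its flow, on their
intervals of definition, belong to $\cl2$. Admissible fields form a Lie algebra
which is closed under $C^2$ convergence on compact sets.
\end{lem}

\begin{proof}
The ``if'' part is clear. Conversely, $\phi_k$ acts on $2$-jets by
\[
(x,y_1,y_2)\longmapsto
\big(\phi_k(x),\ \phi_k'(x)y_1,\ \phi_k''(x)y_1^2+\phi_k'(x)y_2\big).
\]
Uniformly on compact sets over $Q$, this map is
$\id+\eps_k(\widehat X+o(1))$, where
$\widehat X=(X,\,X'y_1,\,X''y_1^2+X'y_2)$ is smooth. By the convergence of
Euler's method, for $t>0$ the iterates $\phi_k^{\lfloor t/\eps_k\rfloor}$
converge in the $C^2$ topology to the time-$t$ map of $X$, on any compact
interval whose trajectory stays in the interior of $Q$. Negative times follow
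by inversion.

Scalar multiples are now admissible. Sums and brackets are obtained from
products and commutators of the flows at small times. Closedness follows from a
diagonal argument.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:C}]
Suppose first that every element of $G$, read in the chart, has zero Schwarzian
derivative wherever it is defined. By minimality, the images of the chart under
$G$ cover the circle, and they form an invariant projective atlas.
Theorem~\ref{t:KG} gives the first alternative.

Otherwise, some $g\in G$ has $\mS(g)\ne0$ at a point of the chart. We show that
the fields $1,x,x^2,x^3$ are admissible. For $1$, this is
Proposition~\ref{p:step2}. Below, $\eps$ runs over the positive powers of
$\mu$, and we write $h_\eps(x)=h(\eps x)/\eps$, so that $h_\eps\in\cl2$
whenever $h\in\cl2$. All expansions hold in $C^2$ on compact sets.

As $g$ is not affine, $g''\ne0$ somewhere. Composing $g$ on both sides with
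translations, we get a $C^3$ map $h\in\cl2$ with
\[
h_\eps(x)=\alpha x+\eps\beta x^2+O(\eps^2),\qquad\alpha>0,\ \beta\ne0.
\]
The map
\[
x\longmapsto h_\eps^{-1}\big(h_\eps(x+1)-\alpha\big)
=x+\eps\,\frac\beta\alpha\,(2x+1)+O(\eps^2)
\]
belongs to $\cl2$. Hence the field $x$ is admissible, and $\cl2$ contains all
increasing affine maps. Next,
$\alpha^{-1}h_\eps(x)=x+\eps(\beta/\alpha)x^2+O(\eps^2)$, so $x^2$ is
admissible. Therefore $\cl2$ contains the germ at $0$ of every increasing
M\"obius map fixing $0$.

Now go to a point where $\mS(g)\ne0$. Composing $g$ with translations and with
such a M\"obius map, we get a $C^3$ map $h\in\cl2$ with $h(0)=0$, $h'(0)=1$,
$h''(0)=0$ and $h'''(0)=6\lambda\ne0$. Then
$h_\eps(x)=x+\eps^2(\lambda x^3+o(1))$, so $x^3$ is admissible.

Since $[x^2,x^j]=(j-2)x^{j+1}$, all polynomial fields are admissible. By
Lemma~\ref{l:flow}, so are all smooth fields. Finally, a compactly supported
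smooth diffeomorphism of $\R$ is the time-one map of a smooth time-dependent
field with compact support. Approximating this field by fields which are
piecewise constant in time, we see that the diffeomorphism belongs to $\cl2$.
\end{proof}

\section{Theorem~\ref{t:B}: Non-amenability}\label{s:B}

Let $G$ be as in Theorem~\ref{t:B}. Assume, for a contradiction, that the action
is amenable, and let $\pi_n$ and $F_n$ be as in and after
Definition~\ref{d:amen}. We treat the two alternatives of Theorem~\ref{t:C} in
turn.

\subsection{The projective case}

Suppose that $G$ lies in the $d$-fold cover of $\PSL(2,\R)$, and let $H$ be its
image in $\PSL(2,\R)$. A projective map is determined by the images of three
points, so the $g_k$ of Definition~\ref{d:discrete} tend to the identity in the
Lie group. Thus $H$ is not discrete. It preserves no probability measure on
$\RP$, because such a measure would lift to a $G$-invariant one.

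The Lie algebra of the closure of $H$ is non-zero and is normalized by $H$. The
normalizer of a proper non-zero subalgebra is compact or has an orbit with at
most two points in $\RP$, so it preserves a probability measure. Hence $H$ is
dense.

For $y\in\RP$, average the images in $\mathrm{Prob}(H)$ of the measures
$\pi_n(x)$ over the $d$ points $x$ above $y$. The resulting maps show that $H$
acts amenably on $\RP$. This contradicts Theorem~\ref{t:CG}.

\subsection{The locally dense case: Correlations of energies}\label{ss:corr}

We now work in the chart given by the second alternative of Theorem~\ref{t:C}.
A finite subset of $\T$ is read in the chart by discarding its points outside
the basin.

Fix a finite set $\Delta\subset(0,1)$ which has at least two points in every
open subinterval of $(0,1)$ of length $\theta/2$. Put
$A_n=\bigcup_{h\in F_n}h^{-1}(\Delta)$, a finite subset of $\T$. Then
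\begin{equation}\label{e:dense}
hA_n\supset\Delta\qquad\text{for every }h\in F_n.
\end{equation}
We have no control on the size of $A_n$, but Proposition~\ref{p:energy} does
not need any. For $x\in\R$ and bounded open intervals $I,J$, define
\[
\Gamma_n(x,I,J)=\sum_{h\in G}\pi_n(x)(h)\,
\big\langle\cE(hA_n,I),\,\cE(hA_n,J)\big\rangle\in[-1,1].
\]
This function is symmetric in $I$ and $J$. Let $Z\subset\R^5$ be the open set
of configurations $z=(x,I,J)$ with $x<\overline I<\overline J$. Passing to a
subsequence, $\Gamma_n$ converges weak-$*$ to some $\Gamma\in L^\infty(Z)$.

\begin{prop}\label{p:const}
The function $\Gamma$ is almost everywhere equal to a constant $c\in[-1,1]$.
\end{prop}

\begin{proof}
Let $g\in G$ be defined, in the chart, on a compact interval $Q$, and let
$z=(x,I,J)$ be a configuration contained in $Q$. In the sum defining
$\Gamma_n(gz)$, replace $\pi_n(gx)$ by $g\,\pi_n(x)$. We obtain
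\[
\sum_{h\in G}\pi_n(x)(h)\,
\big\langle\cE(ghA_n,gI),\,\cE(ghA_n,gJ)\big\rangle,
\]
with an error at most $\|g\,\pi_n(x)-\pi_n(gx)\|_1$. This error tends to $0$ in
$L^1(Q)$. Applying Proposition~\ref{p:energy} and letting $n\to\infty$, we get
\begin{equation}\label{e:quasi}
|\Gamma(gz)-\Gamma(z)|\le
K\Big(|I|\sup_I|\mN(g)|+|J|\sup_J|\mN(g)|\Big)
\end{equation}
for almost every such $z$.

Let $z_0=(x_0,I,J)$ and $z_1$ be two Lebesgue points of $\Gamma$ in $Z$. There
is a compactly supported smooth diffeomorphism $\phi$ of $\R$ with
$\phi(z_0)=z_1$ which is affine on a neighbourhood of $\overline I$ and on a
neighbourhood of $\overline J$. By Theorem~\ref{t:C}, there are $h_k\in G$converging to $\phi$ in $C^2(Q)$, where $Q$ is a compact interval containing
$z_0$ in its interior.

On a small neighbourhood of $z_0$, the right side of \eqref{e:quasi} for
$g=h_k$ tends uniformly to $0$. On the same neighbourhood, $\Gamma\circ h_k$
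tends to $\Gamma\circ\phi$ in $L^1$. Indeed, this is clear for a continuous
function, and it extends to $\Gamma$ by approximation because the Jacobians of
the $h_k$ on $\R^5$ are uniformly bounded below. Hence $\Gamma\circ\phi=\Gamma$
almost everywhere near $z_0$. As $\phi$ induces a diffeomorphism of $Z$, it
follows that $\Gamma(z_1)=\Gamma(z_0)$.
\end{proof}

\subsection{The locally dense case: An approximate fixed point}

Fix $n$ and $h\in F_n$, and abbreviate $\cE(I)=\cE(hA_n,I)$. Consider the
vectors of $\mathbb B$
\[
v_0=\int\cE(I)\,d\kappa(I),\qquad v(I)=\int\cE(J)\,d\kappa_I(J).
\]
By \eqref{e:dense}, $\kappa$-almost every $I$ contains two points of $hA_n$, so
that $\cE(I)=\Phi(v(I))$. Therefore
\begin{equation}\label{e:lower}
\gamma^2\le\|v_0-\Phi(v_0)\|^2
=\left\|\int\big(\Phi(v(I))-\Phi(v_0)\big)\,d\kappa(I)\right\|^2
\le L^2\int\|v(I)-v_0\|^2\,d\kappa(I).
\end{equation}

Let $I,I'$ be independent random intervals with law $\kappa$. Given them, let
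$J,J'$ be independent with law $\kappa_I$. The last integral in \eqref{e:lower}
is the expectation of
\[
\langle\cE(J),\cE(J')\rangle-2\langle\cE(J),\cE(I')\rangle
+\langle\cE(I),\cE(I')\rangle.
\]
Choose also $x$ uniformly in $(-2,-1)$, independently of the intervals, and
average \eqref{e:lower} over $h$ with respect to $\pi_n(x)$. We get
\begin{equation}\label{e:avg}
\gamma^2\le L^2\;\mathbb E\big[\Gamma_n(x,J,J')-2\,\Gamma_n(x,J,I')
+\Gamma_n(x,I,I')\big].
\end{equation}

Each of the three triples in \eqref{e:avg} has an absolutely continuous law on
$\R^5$, which does not depend on $n$. In each of them, the closures of the two
intervals meet with probability at most $\beta=2\|\psi\|_\infty\theta$. Indeed,
for the last two triples this event confines the left endpoint of $I'$, whose
density is $\psi$, to an interval of length at most $2\theta$ determined by the
other interval. For the first triple the same argument applies after rescaling
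$I$ to $(0,1)$.

Outside this event the triple lies in $Z$, up to exchanging the two intervals.
By Proposition~\ref{p:const}, every limit value of each of the three
expectations is within $2\beta$ of $c$. The coefficients in \eqref{e:avg} add
up to zero, and their absolute values add up to $4$. Hence
\[
\gamma^2\le8L^2\beta=16L^2\|\psi\|_\infty\,\theta,
\]
which contradicts \eqref{e:theta}. This proves that the action is not amenable.
The last assertion of Theorem~\ref{t:B} follows from Theorem~\ref{t:AEG}.
\qed

\subsection{Proof of Theorem~\ref{t:A} and of the corollaries}\label{ss:end}

A non-trivial analytic diffeomorphism of the circle has finitely many fixed
points. So all but countably many stabilizers are trivial, and
Theorem~\ref{t:A} follows from Theorem~\ref{t:B}.

\begin{proof}[Proof of Corollary~\ref{c:rot}]
The action is minimal by Denjoy's theorem. By a theorem of Herman
\cite[Ch.~VII]{Her}, a sequence of non-trivial powers of $f$ tends to the
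identity in the $C^1$ topology. So Theorem~\ref{t:A} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rigid}]
If the orbit relation is amenable, then $G$ is locally discrete by
Theorem~\ref{t:A}. Deroin \cite{Der} proved that a finitely generated, locally
discrete subgroup of $\Diff^\omega_+(\T)$ whose action is minimal and expanding
is analytically conjugate to a finite central extension of a cocompact Fuchsian
group. By \cite[Theorem~A]{A}, a finitely generated, locally discrete subgroup
with infinitely many ends is virtually free. This gives the second assertion
and one direction of the first.

Conversely, such a central extension is a discrete subgroup of a finite cover
of $\PSL(2,\R)$, and the circle is the quotient of this cover by a closed
solvable subgroup. The action is then amenable \cite{Z78}, and so is its orbit
relation.
\end{proof}

\begin{thebibliography}{99}

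\bibitem{AEG} S. Adams, G. A. Elliott and T. Giordano, \emph{Amenable actions
of groups}, Trans. Amer. Math. Soc. \textbf{344} (1994).

\bibitem{A} S. Alvarez, D. Filimonov, V. Kleptsyn, D. Malicet, C. Meni\~no,
A. Navas and M. Triestino, \emph{Groups with infinitely many ends acting
analytically on the circle}, J. Topol. \textbf{12} (2019).

\bibitem{AR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable
groupoids}, Monogr. Enseign. Math. \textbf{36}, Geneva, 2000.

\bibitem{Bel} M. Belliart, \emph{Sur certains pseudogroupes de
biholomorphismes locaux de $(\mathbb C^n,0)$}, Bull. Soc. Math. France
\textbf{129} (2001).

\bibitem{BS} Y. Benyamini and Y. Sternfeld, \emph{Spheres in
infinite-dimensional normed spaces are Lipschitz contractible}, Proc. Amer.
Math. Soc. \textbf{88} (1983).

\bibitem{BIS} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, \emph{Local
spectral gap in simple Lie groups and applications}, Invent. Math. \textbf{208}
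(2017).

\bibitem{BG} E. Breuillard and T. Gelander, \emph{On dense free subgroups of
Lie groups}, J. Algebra \textbf{261} (2003).

\bibitem{CG} Y. Carri\`ere and \'E. Ghys, \emph{Relations d'\'equivalence
moyennables sur les groupes de Lie}, C. R. Acad. Sci. Paris S\'er. I
\textbf{300} (1985).

\bibitem{CFW} A. Connes, J. Feldman and B. Weiss, \emph{An amenable equivalence
relation is generated by a single transformation}, Ergodic Theory Dynam.
Systems \textbf{1} (1981).

\bibitem{Der} B. Deroin, \emph{Locally discrete expanding groups of analytic
diffeomorphisms of the circle}, J. Topol. \textbf{13} (2020).

\bibitem{DKN07} B. Deroin, V. Kleptsyn and A. Navas, \emph{Sur la dynamique
unidimensionnelle en r\'egularit\'e interm\'ediaire}, Acta Math. \textbf{199}
(2007).

\bibitem{DKN18} B. Deroin, V. Kleptsyn and A. Navas, \emph{On the ergodic
theory of free group actions by real-analytic circle diffeomorphisms}, Invent.
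Math. \textbf{212} (2018).

\bibitem{Her} M. R. Herman, \emph{Sur la conjugaison diff\'erentiable des
diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES \textbf{49}
(1979).

\bibitem{LR} F. Loray and J. C. Rebelo, \emph{Minimal, rigid foliations by
curves on $\mathbb{CP}^n$}, J. Eur. Math. Soc. \textbf{5} (2003).

\bibitem{Nak} I. Nakai, \emph{Separatrices for non solvable dynamics on
$(\mathbb C,0)$}, Ann. Inst. Fourier \textbf{44} (1994).

\bibitem{Nav11} A. Navas, \emph{Groups of circle diffeomorphisms}, University
of Chicago Press, 2011.

\bibitem{Nav18} A. Navas, \emph{Group actions on 1-manifolds: a list of very
concrete open questions}, Proc. ICM 2018; arXiv:1712.06462.

\bibitem{OAI} OpenAI, \emph{Thompson's group $F$ is nonamenable}, preprint,
2026 (cited from memory, for attribution only).

\bibitem{Reb} J. C. Rebelo, \emph{Ergodicity and rigidity for certain subgroups
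of $\Diff^\omega(S^1)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{32} (1999).

\bibitem{Z78} R. J. Zimmer, \emph{Amenable ergodic group actions and an
application to Poisson boundaries of random walks}, J. Funct. Anal. \textbf{27}
(1978).

\bibitem{Z87} R. J. Zimmer, \emph{Amenable actions and dense subgroups of Lie
groups}, J. Funct. Anal. \textbf{72} (1987).

\end{thebibliography}

\end{document}
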